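\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\db}{\bar{\partial}_{b}}
\newcommand{\dbs}{\bar{\partial}_{b}^{\ast}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\ca}{\mathcal{C}}
\newcommand{\ba}{\bar{\alpha}}
\newcommand{\bb}{\bar{\beta}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}
\title[Positive mass theorem with arbitrary ends]{Positive mass theorem on pseudohermitian manifolds with arbitrary ends}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study complete pseudohermitian manifolds of dimension $2n+1\geq 5$ with nonnegative Tanaka-Webster scalar curvature and a distinguished end that is asymptotically flat of any order greater than $n$. We prove that the mass of this end is at least its capacity, and we describe the case of equality. No asymptotics are imposed on the other ends. We assume either a divisibility condition on $c_{1}$ or that compact subsets embed in closed CR manifolds. The first condition is automatic for spherical manifolds, the second when there are finitely many ends and all are asymptotically flat. We also show that completeness cannot be replaced by a p-minimal boundary, and that the Penrose inequality for trapped hypersurfaces fails with every constant.
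\end{abstract}

\maketitle

\section{Introduction and statement of the results}

A pseudohermitian manifold $(N,J,\theta)$ is a strictly pseudoconvex CR manifold of dimension $2n+1$ with a chosen contact form. The flat model is the Heisenberg group $(H_{n},\mathring{J},\mathring{\theta})$. Under a change of contact form, the Tanaka-Webster scalar curvature $W$ is governed by the operator $L_{b}=b_{n}\Delta_{b}+W$, where $b_{n}=2+\frac{2}{n}$ (notation is collected in the Appendix). An end $E$ of $N$ that is asymptotic to $H_{n}$ has a mass $\m(E)$. It also has a capacity
\begin{equation}
\ca(E):=\inf_{f}\int_{N}(b_{n}|\nabla_{b}f|^{2}+Wf^{2})\,dV,  \label{cap}
\end{equation}
where $f$ runs over the smooth functions that equal $1$ near the infinity of $E$ and vanish outside the union of $E$ and a compact set. Our goal is the inequality $\m(E)\geq\ca(E)$ for complete manifolds with $W\geq 0$. We first recall the earlier work.

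The sign of the mass matters for the CR Yamabe problem of Jerison and Lee \cite{JL}. In dimension 3, Cheng, Malchiodi and Yang \cite{CMY} defined the p-mass and proved a positive mass theorem when the CR Paneitz operator is nonnegative. Takeuchi \cite{Tak} showed that this operator is nonnegative on closed embeddable manifolds. Cheng, Chiu and Yang \cite{CCY} treated blow-ups of closed spherical manifolds for $n\geq 3$, and for $n=2$ under a condition on the Green's function. Cheng and Chiu \cite[Theorem 1.1]{CC} then proved the theorem for 5-dimensional spherical spin manifolds with a single end, on which the structure has a prescribed expansion of order $2n$. The survey \cite{Ch} also sketches a conditional argument for pseudo-Einstein manifolds. In Riemannian geometry, manifolds with arbitrary further ends are treated in \cite{BC}, \cite{LUY}, \cite{Zhu} and \cite{CZ}, and the corresponding mass-capacity inequality in \cite{BZ} and \cite{Bi}.

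Throughout, $n\geq 2$. Manifolds are smooth, connected and, unless we say otherwise, without boundary. Completeness refers to the Carnot-Carath\'{e}odory distance. Asymptotically flat ends of order $\tau>n$ and their mass are defined in Section \ref{SAF}. As the homogeneous dimension is $2n+2$, the range $\tau>n$ corresponds to Bartnik's range \cite{B}. For the ends considered in \cite{CC}, $\m(E)$ is $\frac{2n+2}{n+2}$ times the p-mass. Let $\xi$ be the contact bundle. We use two conditions on $(N,J)$.

\begin{itemize}
\item[(A)] For some divisor $d\geq 2$ of $n$, the values of $c_{1}(\xi_{1,0})$ on $\pi_{2}(N)$ are multiples of $d$.
\item[(B)] Every compact subset of $N$ has a neighborhood that is CR equivalent to an open subset of a closed strictly pseudoconvex CR manifold.
\end{itemize}

\noindent For $n=2$, (A) says that the universal cover of $N$ is spin.

\begin{theorem}
\label{PMT} Let $(N,J,\theta)$ be a complete pseudohermitian manifold of dimension $2n+1\geq 5$ with $W\geq 0$, and let $E$ be an asymptotically flat end of order $\tau>n$. If (A) or (B) holds, then
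\begin{equation}
\m(E)\geq\ca(E)\geq 0.  \label{main}
\end{equation}
We have $\m(E)=\ca(E)$ if and only if $(N,J,\theta)$ is isomorphic to $(H_{n}\setminus\Lambda,\mathring{J},u^{2/n}\mathring{\theta})$, where $\Lambda$ is compact, $E$ corresponds to a neighborhood of infinity, and $u\to 1$ there. We have $\m(E)=0$ if and only if $(N,J,\theta)$ is isomorphic to $(H_{n},\mathring{J},\mathring{\theta})$.
\end{theorem}

\begin{corollary}
\label{Cor} The hypothesis ``(A) or (B)'' can be omitted from Theorem \ref{PMT} in each of the following cases:

(1) $J$ is spherical;

(2) $N$ is the union of a compact set and finitely many asymptotically flat ends of order greater than $n$.
\end{corollary}

Each of the two cases contains \cite[Theorem 1.1]{CC}. The nonnegativity of the mass can also be localized, as in the Riemannian result of \cite{CZ}. Put $N_{D}:=\{x\in N:\operatorname{dist}(x,E)\leq D\}$.

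\begin{theorem}
\label{Loc} For every asymptotically flat end $(E,J,\theta)$ of order $\tau>n$ with $\m(E)<0$ there is a number $D$ with the following property. If $E$ is an end of a pseudohermitian manifold $N$ satisfying (A) or (B), then either $N_{D}$ is incomplete or $W<0$ somewhere in $N_{D}$.
\end{theorem}

Both conditions allow an argument of Witten's type \cite{Wi}. Under (A) we use $(0,q)$-forms with values in the power $K^{1-q/n}$ of the canonical bundle. For these, the Reeb derivative and the Ricci tensor both drop out of the Weitzenb\"{o}ck formula. This cancellation is due to Leitner \cite{Lei}, and the spinor argument of \cite{CC} rests on a cancellation of the same kind for $n=2$. Under (B) we use sections of $K$ itself, through the inequality
\begin{equation}
\int_{N}(|\nabla^{\prime}\eta|^{2}+W|\eta|^{2})\,dV\leq(n+1)\int_{N}|\db\eta|^{2}\,dV,\qquad\eta=\dbs\phi.  \label{key}
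\end{equation}
For $n=1$ this is the nonnegativity of the Paneitz operator. We prove it by extending Takeuchi's use of a K\"{a}hler filling, and we apply it in the spirit of \cite{CMY}. In neither case do we solve a Dirac equation, which is why the other ends may be arbitrary. The step from $\m\geq 0$ to (\ref{main}) is the conformal deformation used in \cite{BZ} and \cite{Bi}. We have not been able to decide whether Theorem \ref{PMT} holds when both (A) and (B) fail.

Riemannian geometry suggests two further statements: positivity of the mass in the presence of a minimal boundary, and the Penrose inequality \cite{HI}, \cite{Br}. Their CR analogues are false.

\begin{theorem}
\label{Pen} Let $n\geq 2$.

(1) For every $\epsilon>0$ there is a complete asymptotically flat structure on $\mathbb{R}^{2n+1}$ with $W>0$ and $\m<\epsilon$, and a smooth compact domain $\Omega$, such that $\partial\Omega$ has negative outward p-mean curvature and every smooth closed hypersurface enclosing $\Omega$ has p-area at least $1$.

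(2) There is a pseudohermitian manifold with compact connected p-minimal boundary, consisting of a compact set and one asymptotically flat end, with $W>0$ and $\m<0$.

The boundaries in (1) and (2) have no characteristic points.
\end{theorem}

Cheng, Chiu and Kao \cite[Corollary 1.3]{CCK} bound the p-mass from below for a p-minimal boundary, assuming that a certain spinor solves the Dirac equation. By (2), some assumption of this kind is necessary. Section \ref{SEx} gives examples for Theorem \ref{PMT}.

\section{Powers of the canonical bundle}

\subsection{Fractional powers}

Let $K:=\Lambda^{n}\xi_{1,0}^{\ast}$. In the frame $\Xi:=\theta^{1}\wedge\cdots\wedge\theta^{n}$ its connection form is $-\theta_{\gamma}{}^{\gamma}$. By $K^{a}$ we mean any Hermitian line bundle with a unitary connection whose curvature is $a$ times that of $K$. Over a simply connected set with a unitary coframe, $K^{a}$ has a unit section $\ell$ with $\nabla\ell=-a\theta_{\gamma}{}^{\gamma}\otimes\ell$.

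\begin{lemma}
\label{root} If (A) holds, then the universal cover $\tilde{N}$ carries a bundle $K^{1-q/n}$ for some integer $q$ with $1\leq q\leq n-1$.
\end{lemma}

\begin{proof}
Since $H_{2}(\tilde{N};\mathbb{Z})=\pi_{2}(N)$, the Chern form of $K$ divided by $d$ has integral periods on $\tilde{N}$. It is therefore the Chern form of a unitary connection on a line bundle. Take $q=n-n/d$.
\end{proof}

\subsection{Weitzenb\"{o}ck-type formula}

Consider $(0,q)$-forms with values in $K^{a}$, and declare the forms $\psi_{I}:=\theta^{\bar{I}}\otimes\ell$, $|I|=q$, orthonormal. Let $\varepsilon_{\alpha}:=\theta^{\ba}\wedge$ and $\iota_{\alpha}:=Z_{\ba}\lrcorner$. Then
\begin{equation}
\nabla\psi_{I}=(\theta_{\gamma}{}^{\kappa}\varepsilon_{\kappa}\iota_{\gamma}-a\theta_{\gamma}{}^{\gamma})\psi_{I},\qquad\db=\varepsilon_{\alpha}\nabla_{\ba},\qquad\dbs=-\iota_{\alpha}\nabla_{\alpha}.  \label{conn}
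\end{equation}
We have $\db^{2}=0$, because the curvature of $K$ has no $(0,2)$-part by (\ref{curv}). For $1\leq q\leq n-1$ the operator $\Box_{b}=\db\dbs+\dbs\db$ is subelliptic, hence hypoelliptic \cite{FK}. Put $p:=q/n$, $\Pi_{\alpha\beta}:=\varepsilon_{\alpha}\iota_{\beta}-p\delta_{\alpha\beta}$, $\Ric:=R_{\beta\ba}\varepsilon_{\alpha}\iota_{\beta}$ and
\begin{equation*}
Y(\psi):=\langle\Pi_{\alpha\beta}\psi_{\ba},\psi\rangle Z_{\beta}-\langle\Pi_{\beta\alpha}\psi_{\alpha},\psi\rangle Z_{\bb}.
\end{equation*}
To a unitary frame we attach the real vector field
\begin{equation}
U:=U_{\beta}Z_{\bb}+\overline{U_{\beta}}Z_{\beta},\qquad U_{\beta}:=\frac{\theta_{\gamma}{}^{\gamma}(Z_{\beta})-n\,\theta_{\beta}{}^{\gamma}(Z_{\gamma})}{n-1}.  \label{U}
\end{equation}

\begin{proposition}
\label{WF} (cf. \cite{Lei}) For every $K^{a}$-valued $(0,q)$-form $\psi$,
\begin{equation}
\begin{split}
\dv Y(\psi)={}&p|\nabla^{\prime}\psi|^{2}+(1-p)|\nabla^{\prime\prime}\psi|^{2}-|\db\psi|^{2}-|\dbs\psi|^{2}\\
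&+apW|\psi|^{2}+(1-p-a)\langle\Ric\psi,\psi\rangle.
\end{split}
\label{wf}
\end{equation}
The mean of $Y(\psi_{I})$ over all $I$ equals $p(1-p)U$.
\end{proposition}

\begin{proof}
From $\iota_{\beta}\varepsilon_{\alpha}+\varepsilon_{\alpha}\iota_{\beta}=\delta_{\alpha\beta}$ we get
\begin{align*}
|\db\psi|^{2}&=(1-p)|\nabla^{\prime\prime}\psi|^{2}-\langle\Pi_{\alpha\beta}\psi_{\ba},\psi_{\bb}\rangle,\\
|\dbs\psi|^{2}&=p|\nabla^{\prime}\psi|^{2}+\langle\Pi_{\beta\alpha}\psi_{\alpha},\psi_{\beta}\rangle.
\end{align*}
This accounts for the first line of (\ref{wf}). The remaining part of $\dv Y$ is $-\langle\Pi_{\alpha\beta}(\psi_{\beta\ba}-\psi_{\ba\beta}),\psi\rangle$, and by (\ref{comm})
\begin{equation*}
\psi_{\beta\ba}-\psi_{\ba\beta}=i\delta_{\alpha\beta}\psi_{0}+\mathcal{R}_{\beta\ba}\psi,\qquad\mathcal{R}_{\beta\ba}:=aR_{\beta\ba}-R_{\gamma\bar{\kappa}\beta\ba}\varepsilon_{\kappa}\iota_{\gamma}.
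\end{equation*}
The term $\psi_{0}$ disappears since $\Pi_{\alpha\alpha}=0$. The symmetry of $R_{\gamma\bar{\kappa}\beta\ba}$ in $\gamma,\beta$ gives $\varepsilon_{\alpha}\iota_{\beta}\mathcal{R}_{\beta\ba}=(a-1)\Ric$, while $\mathcal{R}_{\alpha\ba}=aW-\Ric$. This proves (\ref{wf}).

On $\Lambda^{0,q}$, the operator $\Pi_{\beta\alpha}$ is trace free and the normalized trace of $\Pi_{\beta\alpha}\varepsilon_{\kappa}\iota_{\gamma}$ is
\begin{equation*}
\frac{p(1-p)}{n-1}(n\delta_{\alpha\kappa}\delta_{\beta\gamma}-\delta_{\alpha\beta}\delta_{\kappa\gamma}).
\end{equation*}
Together with (\ref{conn}), this gives the last assertion.
\end{proof}

\subsection{An inequality for sections of $K$}

For a section $\eta$ of $K$ we have $|\db\eta|=|\nabla^{\prime\prime}\eta|$ and, by (\ref{comm}),
\begin{equation}
\eta_{\beta\bb}-\eta_{\bb\beta}=in\eta_{0}+W\eta.  \label{commK}
\end{equation}
Put
\begin{equation*}
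\mathcal{P}(\eta):=|\nabla^{\prime}\eta|^{2}-(n+1)|\nabla^{\prime\prime}\eta|^{2}+W|\eta|^{2}.
\end{equation*}
The next theorem is (\ref{key}).

\begin{theorem}
\label{Pan} Assume (B). If $\eta=\dbs\phi$ for a smooth compactly supported $K$-valued $(0,1)$-form $\phi$, then $\int_{N}\mathcal{P}(\eta)\,dV\leq 0$.
\end{theorem}

\begin{proof}
By (B), after extending $\theta$ from a neighborhood of the support of $\phi$, we may work on a closed manifold $M$. It is embeddable by \cite{BdM}, so by \cite[Theorem 8.1]{Lem} it bounds a strictly pseudoconvex domain $X$ in a projective manifold of dimension $n+1$. Let $\omega$ be a K\"{a}hler form. Write $\Xi_{\beta}:=Z_{\beta}\lrcorner\,\Xi$, and extend $-\phi_{\bb}\Xi_{\beta}$ to a smooth $(n-1,0)$-form $\varphi$ on $\bar{X}$. The restriction of $\partial\varphi$ to $\xi_{1,0}$ is $\eta$.

By Kohn's solution of the $\bar{\partial}$-Neumann problem \cite{FK}, a smooth $(n+1,1)$-form on $\bar{X}$ is the sum of a $\bar{\partial}$-closed form and a form orthogonal to the range of $\bar{\partial}$, both smooth on $\bar{X}$. Up to a constant, $\omega\wedge$ is the Hodge star isomorphism $\Lambda^{n,0}\to\Lambda^{n+1,1}$. Decomposing $\omega\wedge\partial\varphi$, we thus get $\partial\varphi=\Psi+\Psi^{\prime}$ with $(n,0)$-forms satisfying
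\begin{equation*}
\omega\wedge\bar{\partial}\Psi=0,\qquad\int_{X}\Psi^{\prime}\wedge d\bar{\Upsilon}=0\quad\text{for all smooth $(n+1,0)$-forms $\Upsilon$ on $\bar{X}$.}
\end{equation*}
By Stokes' theorem, the second condition says that $\partial\Psi^{\prime}=0$ and that $\Psi^{\prime}$ vanishes on $\xi_{1,0}$. So $d\Psi$ is a primitive $(n,1)$-form, and the pointwise Hodge-Riemann relation gives
\begin{equation}
i^{(n+1)^{2}}\int_{X}d\Psi\wedge d\bar{\Psi}\leq 0.  \label{HR}
\end{equation}

On $M$ we have $\Psi=\eta\,\Xi+g^{\beta}\theta\wedge\Xi_{\beta}$ for some $g^{\beta}$. By (\ref{SE}),
\begin{equation*}
d\Psi=(\eta_{0}-g^{\beta}{}_{,\beta})\,\theta\wedge\Xi+(\eta_{\bb}-ig^{\beta})\,\theta^{\bb}\wedge\Xi+\theta\wedge(\text{a form of type }(n-1,1)).
\end{equation*}
Hence
\begin{equation*}
d\Psi\wedge\bar{\Psi}=\big(\eta_{0}\bar{\eta}-g^{\beta}{}_{,\beta}\bar{\eta}-\eta_{\bb}\overline{g^{\beta}}+i|g|^{2}\big)\,\theta\wedge\Xi\wedge\bar{\Xi}.
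\end{equation*}
The form $i^{n^{2}}\theta\wedge\Xi\wedge\bar{\Xi}=dV/n!$ defines the boundary orientation, and $d(d\Psi\wedge\bar{\Psi})=(-1)^{n+1}d\Psi\wedge d\bar{\Psi}$. After an integration by parts on $M$, (\ref{HR}) becomes
\begin{equation*}
\int_{M}\Big(-i\eta_{0}\bar{\eta}-|\nabla^{\prime\prime}\eta|^{2}+\sum_{\beta}|g^{\beta}+i\eta_{\bb}|^{2}\Big)dV\leq 0.
\end{equation*}
By (\ref{commK}), the first two terms integrate to $\frac{1}{n}\int\mathcal{P}(\eta)\,dV$.
\end{proof}

On an end we shall take $\eta$ to be a Jacobian. For functions $f=(f^{1},\dots,f^{n})$ let $\eta(f):=\partial_{b}f^{1}\wedge\cdots\wedge\partial_{b}f^{n}$. Let $C_{j\ba}$ be the same product with the $j$-th factor replaced by $\theta^{\alpha}$. Since $f_{\alpha\beta}^{j}$ is symmetric, $C_{j\ba,\alpha}=0$, and therefore
\begin{equation}
\eta(f)=-\dbs(f^{1}C_{1\ba}\theta^{\ba}).  \label{exact}
\end{equation}

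\begin{lemma}
\label{Jac} Let $\eta=\eta(f)$ and $\mu_{\ba\bb}:=C_{j\ba}f_{\bb}^{j}$. Then $\mathcal{P}(\eta)=\dv V(f)+e(f)$, where
\begin{align*}
V(f)&:=\re\big[\eta_{\beta}\bar{\eta}Z_{\bb}+(n\mu_{\ba\bb,\alpha}-(n+1)\eta_{\bb})\bar{\eta}Z_{\beta}-n\mu_{\ba\bb}\overline{\eta_{\bb}}Z_{\alpha}\big],\\
e(f)&:=n\re\big[\mu_{\ba\bb}(\overline{\eta_{\bb\ba}}+iA_{\alpha\beta}\bar{\eta})\big].
\end{align*}
\end{lemma}

\begin{proof}
We have $\eta_{\bb}=C_{j\ba}f_{\alpha\bb}^{j}$ and $\eta_{0}=C_{j\ba}f_{\alpha 0}^{j}$. So (\ref{commf}) gives
\begin{equation}
\eta_{\bb}=\mu_{\ba\bb,\alpha}+iC_{j\bb}f_{0}^{j},\qquad\eta_{\bb\beta}-i\eta_{0}=\mu_{\ba\bb,\alpha\beta}+iA_{\alpha\beta}\mu_{\ba\bb}.  \label{mu}
\end{equation}
On the other hand, (\ref{commK}) gives
\begin{equation*}
\mathcal{P}(\eta)=\dv\re\big[\eta_{\beta}\bar{\eta}Z_{\bb}-(n+1)\eta_{\bb}\bar{\eta}Z_{\beta}\big]+n\re\big[(\eta_{\bb\beta}-i\eta_{0})\bar{\eta}\big].
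\end{equation*}
Insert (\ref{mu}) and move both derivatives from $\mu$ to $\bar{\eta}$.
\end{proof}

\section{Asymptotically flat ends}
\label{SAF}

On $H_{n}$ we use the CR functions $z^{\alpha},w$ and the norm $\rho=|w|^{1/2}$ of the Appendix. We write $f=O(\rho^{s})$ if, for each $k\geq 0$, all $k$-fold derivatives of $f$ along $\mathring{Z}_{\alpha},\mathring{Z}_{\ba}$ are bounded by $C_{k}\rho^{s-k}$ near infinity.

\begin{definition}
A closed subset $E\subset N$ is an \textbf{asymptotically flat end of order} $\tau$ if it is diffeomorphic to $\{\rho\geq\rho_{0}\}\subset H_{n}$, if $W\in L^{1}(E)$, and if for some unitary coframe
\begin{equation}
\begin{split}
\theta&=(1+O(\rho^{-\tau}))\mathring{\theta}+O(\rho^{1-\tau})_{\beta}dz^{\beta}+O(\rho^{1-\tau})_{\bb}dz^{\bb},\\
\theta^{\alpha}&=dz^{\alpha}+O(\rho^{-\tau})_{\beta}^{\alpha}dz^{\beta}+O(\rho^{-\tau})_{\bb}^{\alpha}dz^{\bb}+O(\rho^{-1-\tau})^{\alpha}\mathring{\theta}.
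\end{split}
\label{af}
\end{equation}
\end{definition}

Lowering $\tau$, we assume from now on that $n<\tau<2n$. After a dilation, the structure on $\{r/2\leq\rho\leq 4r\}$ is within $C_{k}r^{-\tau}$ of the flat one in $C^{k}$, for every $k$. Hence the horizontal connection coefficients are $O(\rho^{-1-\tau})$, and the curvature and torsion are $O(\rho^{-2-\tau})$. Also $Z_{\alpha}-\mathring{Z}_{\alpha}$ and its conjugate map $O(\rho^{s})$ to $O(\rho^{s-1-\tau})$. Note that $\rho^{-s}\in L^{2}(E)$ exactly when $s>n+1$.

We fix a cutoff function $\chi$ that is supported in the interior of $E$ and equals $1$ near infinity. Let $\zeta_{r}$ be a rescaled cutoff function that vanishes on $\{\rho\geq 2r\}$ and equals $1$ on $N\setminus\{\rho>r\}$.

\subsection{Pseudohermitian mass}

For a horizontal vector field $X$ on $E$ let
\begin{equation*}
\Fl(X):=\lim_{r\to\infty}\oint_{\rho=r}X\lrcorner\,dV.
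\end{equation*}
We write $\equiv$ for equality up to terms bounded by $C\rho^{-1-2\tau}$. Since $\tau>n$, such terms do not affect $\Fl$. The \textbf{mass} of $E$ is
\begin{equation*}
\m(E):=\Fl(U),\qquad\text{with $U$ as in (\ref{U}).}
\end{equation*}

\begin{lemma}
\label{null} Let $X_{1},\dots,X_{2n}$ denote the fields $Z_{\alpha},Z_{\ba}$. Suppose that $k^{ij}=-k^{ji}$, $|k^{ij}|\leq C\rho^{-\tau}$ and $k^{ij}d\theta(X_{i},X_{j})=0$. Then $\Fl((X_{i}k^{ij})X_{j})=0$.
\end{lemma}

\begin{proof}
The field $X:=\dv(k^{ij}X_{i})X_{j}+\frac{1}{2}k^{ij}[X_{i},X_{j}]$ is horizontal and $X\equiv(X_{i}k^{ij})X_{j}$. By Cartan's formula, $2X\lrcorner\,dV=d(k^{ij}X_{i}\lrcorner X_{j}\lrcorner\,dV)$.
\end{proof}

\begin{lemma}
\label{mass} (1) The mass exists and is independent of the coordinates and the coframe in (\ref{af}).

(2) If $0<u=1+O(\rho^{-\tau})$ and $\Delta_{b}u\in L^{1}(E)$, then $u^{2/n}\theta$ has mass $\m(E)-b_{n}\Fl(\nabla_{b}u)$.

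(3) For the ends of \cite[Definition 3.1]{CC}, with the error terms understood as above, $\m(E)$ is $\frac{2n+2}{n+2}$ times the p-mass.
\end{lemma}

\begin{proof}
(1) All powers of $K$ exist over $E$. Proposition \ref{WF} with $q=1$ and $a=1-p$ shows that $\dv U=W+O(\rho^{-2-2\tau})$, which is integrable. So the flux exists and can be computed along any exhaustion.

In any admissible coordinates $\rho$ is comparable to the distance from a fixed point, because $|\nabla_{b}\rho|\leq C$ and, by rescaling, any two points of $\{r\leq\rho\leq 2r\}$ are joined in $\{\rho\geq r/2\}$ by a horizontal path of length at most $Cr$. Two admissible frames are related by a unitary matrix $g$ with $|\nabla_{b}g|\leq C\rho^{-1-\tau}$. So $g$ tends to a constant at the rate $\rho^{-\tau}$. Constant rotations do not change $U$, so let $g=\exp k$ with $k$ skew-Hermitian and $|k|\leq C\rho^{-\tau}$. If $\tilde{k}$ is the trace-free part of $k$, the change of $U$ is
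\begin{equation*}
\equiv-\frac{n}{n-1}\big[(Z_{\gamma}\tilde{k}_{\beta}{}^{\gamma})Z_{\bb}-(Z_{\bb}\tilde{k}_{\beta}{}^{\gamma})Z_{\gamma}\big].
\end{equation*}
This has no flux, by Lemma \ref{null}.

(2) We have $\theta_{\beta}{}^{\gamma}(Z_{\gamma})=\dv Z_{\beta}$ and $\theta_{\gamma}{}^{\gamma}(Z_{\beta})=\dv Z_{\beta}+\theta^{\gamma}([Z_{\beta},Z_{\gamma}])$. Replace $\theta,Z_{\alpha}$ by $e^{2f}\theta,e^{-f}Z_{\alpha}$. Apart from the factor $e^{-f}$, these two quantities increase by $(2n+1)f_{\beta}$ and $(n+2)f_{\beta}$ respectively. So $U_{\beta}$ decreases by $(2n+2)f_{\beta}$. Take $f=\frac{1}{n}\log u$.

(3) The p-mass is the flux of $-2\re[\theta_{\gamma}{}^{\gamma}(Z_{\beta})Z_{\bb}]$. In \cite{CC}, $\theta$ and $Z_{\alpha}$ agree with $e^{2f}\mathring{\theta}$ and $e^{-f}\mathring{Z}_{\alpha}$, where $f=\mathrm{const}\cdot\rho^{-2n}$, up to terms that change the two quantities above by $O(\rho^{-2n-2})$. The two masses are therefore $-(n+2)\Fl(\nabla_{b}f)$ and $-(2n+2)\Fl(\nabla_{b}f)$.
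\end{proof}

\begin{lemma}
\label{massV} For $z=(z^{1},\dots,z^{n})$ we have $\Fl(V(z))=\m(E)$.
\end{lemma}

\begin{proof}
By polar decomposition and Lemma \ref{mass} (1), we may assume that the matrix $(Z_{\beta}z^{\alpha})=I+O(\rho^{-\tau})$ is Hermitian. Then
\begin{equation*}
z_{\beta\gamma}^{\alpha}\equiv Z_{\gamma}Z_{\beta}z^{\alpha}-\theta_{\beta}{}^{\alpha}(Z_{\gamma}),\qquad\overline{z_{\alpha\bar{\gamma}}^{\beta}}\equiv Z_{\gamma}Z_{\beta}z^{\alpha}+\theta_{\beta}{}^{\alpha}(Z_{\gamma}).
\end{equation*}
For $\eta=\eta(z)$ we have $\eta_{\beta}\equiv z_{\gamma\beta}^{\gamma}$ and $\eta_{\bb}\equiv z_{\gamma\bb}^{\gamma}$. Subtracting and taking the two traces gives
\begin{equation*}
2\theta_{\gamma}{}^{\gamma}(Z_{\beta})\equiv\overline{\eta_{\bb}}-\eta_{\beta},\qquad 2\theta_{\beta}{}^{\gamma}(Z_{\gamma})\equiv\overline{z_{\gamma\bar{\gamma}}^{\beta}}-\eta_{\beta}.
\end{equation*}
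Moreover $\mu_{\ba\bb}=z_{\bb}^{\alpha}+O(\rho^{-2\tau})=O(\rho^{-\tau})$. So (\ref{commf}) and (\ref{mu}) give $z_{\gamma\bar{\gamma}}^{\beta}\equiv\mu_{\bb\ba,\alpha}+n(\eta_{\bb}-\mu_{\ba\bb,\alpha})$. Altogether
\begin{equation*}
2\overline{U_{\beta}}\equiv\big[\overline{\eta_{\beta}}-(n+1)\eta_{\bb}+n\mu_{\ba\bb,\alpha}\big]+\frac{n}{n-1}(\mu_{\ba\bb}-\mu_{\bb\ba})_{,\alpha}.
\end{equation*}
Multiply by $Z_{\beta}$ and take real parts. The left side becomes $U$, the bracket becomes a field $\equiv V(z)$, and the last term has no flux by Lemma \ref{null}.
\end{proof}

\subsection{Estimates on the end}

\begin{lemma}
\label{est} (1) There is a compact set $B\subset E$ such that every Lipschitz function $g$ on $E$ that vanishes near infinity satisfies
\begin{equation}
\|g/\rho\|_{L^{2}(E)}\leq C\big(\|\nabla_{b}g\|_{L^{2}(E)}+\|g\|_{L^{2}(B)}\big).  \label{hardy}
\end{equation}

(2) Let $P$ be $L_{b}$, or $\Box_{b}$ on $(0,1)$-forms. If $P\phi=O(\rho^{-2-s})$ and $\int_{r\leq\rho\leq 2r}|\phi|^{2}dV\leq Cr^{2n+2-2s}$ for large $r$, then $\phi=O(\rho^{-s})$.

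(3) If $L_{b}v=0$ on $E$ and $v\to 1$ at infinity, then $v=1+O(\rho^{-\tau})$.
\end{lemma}

\begin{proof}
(1) The field $X:=\rho^{-2}\re(z^{\alpha}Z_{\alpha})$ satisfies $|X|\leq C/\rho$ and, for large $\rho$,
\begin{equation*}
\dv X=\big(n-(\operatorname{Im}w)^{2}/|w|^{2}+O(\rho^{-\tau})\big)\rho^{-2}\geq\tfrac{1}{2}\rho^{-2}.
\end{equation*}
Cut $g$ off to this region and use $\int g^{2}\dv X=-2\int gXg$.

(2) Apply the interior subelliptic estimates \cite{FK}, \cite{FS} on rescaled annuli. The constants are uniform because the rescaled structures converge smoothly.

(3) By (2), $v=O(1)$. So $g:=\chi(1-v)$, viewed on $H_{n}$, satisfies $\mathring{\Delta}_{b}g=O(\rho^{-2-\tau})$. As $\tau<2n$, the convolution of $\mathring{\Delta}_{b}g$ with the fundamental solution $c\rho^{-2n}$ \cite{FS} is bounded by $C\rho^{-\tau}$. It equals $g$ by the maximum principle. Now apply (2) with $s=\tau$.
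\end{proof}

Completeness enters the proof of $\m\geq 0$ only through the next lemma.

\begin{lemma}
\label{cut} Suppose that $N_{D}$ is complete, and let $\Omega_{D}:=\{\operatorname{dist}(\cdot,E)<D\}$. Let $\sigma\in L^{2}(\Omega_{D})$ be a $K^{a}$-valued form such that the distribution $h:=\dbs\sigma$ is smooth and $\db h=0$. Then $\|h\|_{L^{2}(E)}\leq 4\|\sigma\|/D$.
\end{lemma}

\begin{proof}
Let $\zeta:=\zeta_{r}\max\{0,1-2\operatorname{dist}(\cdot,E)/D\}$. By the Hopf-Rinow theorem for length spaces, $\zeta$ has compact support in $\Omega_{D}$. For large $r$ its weak horizontal gradient is bounded by $2/D$. By Friedrichs' lemma we may use $\zeta^{2}h$ as a test form, so
\begin{equation*}
\|\zeta h\|^{2}=(\sigma,\db(\zeta^{2}h))=(\sigma,2\zeta\,\db\zeta\wedge h)\leq\frac{4}{D}\|\sigma\|\,\|\zeta h\|.
\end{equation*}
Let $r\to\infty$.
\end{proof}

\subsection{Closing up the ends}

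A slowly decaying end need not have a smooth one-point compactification. We therefore embed it in $\mathbb{C}^{n+1}$, adapting the method of \cite{BdM}, and flatten it there.

\begin{proposition}
\label{close} If $N$ is the union of a compact set and finitely many asymptotically flat ends of order greater than $n$, then (B) holds.
\end{proposition}

\begin{proof}
Extend $\rho$ from the ends to a positive function on $N$. Let $\mathcal{H}$ be the completion of the compactly supported $(0,1)$-forms in the norm $(\|\nabla\phi\|^{2}+\|\phi/\rho\|^{2})^{1/2}$. Formula (\ref{wf}) with $a=0$, the decay of the Ricci tensor and (\ref{hardy}) give
\begin{equation*}
\|\phi\|_{\mathcal{H}}^{2}\leq C\big(\|\db\phi\|^{2}+\|\dbs\phi\|^{2}+\|\phi\|_{L^{2}(B^{\prime})}^{2}\big)
\end{equation*}
for a compact set $B^{\prime}$. The map $\mathcal{H}\to L^{2}(B^{\prime})$ is compact. Hence $\mathcal{K}:=\mathcal{H}\cap\ker\db\cap\ker\dbs$ is finite dimensional, and $\Box_{b}\phi=g$ has a solution in $\mathcal{H}$ whenever $\rho g\in L^{2}$ and $(g,h)=0$ for all $h\in\mathcal{K}$.

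Fix an end $E$, and let $f$ be one of the functions $z^{\alpha}/w$, $1/w$. We claim that $g:=\db(\chi f)$ meets these conditions. If $F=O(\rho^{-1})$ is CR for the flat structure, then $\db(\chi F)=O(\rho^{-2-\tau})$, so $\rho\,\db(\chi F)\in L^{2}$. For $h\in\mathcal{K}$ put $l(F):=(\db(\chi F),h)$. If $F\in L^{2}(E)$, then $l(F)=\lim_{r}(\db(\zeta_{r}\chi F),h)=0$. For $s>0$ let
\begin{equation*}
f_{s}:=\frac{fw}{w+is}=\sum_{j=0}^{n}(-is)^{j}fw^{-j}+O(\rho^{-2n-3}).
\end{equation*}
Then $l(f_{s})$ is a polynomial in $s$ with constant term $l(f)$. Since $\operatorname{Im}w\geq 0$, we have $f_{s}=O(\rho^{-1})$ uniformly in $s$, and $f_{s}\to 0$ locally smoothly as $s\to\infty$. By dominated convergence $l(f_{s})\to 0$. So the polynomial vanishes, and the claim follows.

Let $\phi\in\mathcal{H}$ solve $\Box_{b}\phi=g$. The smooth form $\dbs\db\phi=g-\db\dbs\phi$ is $\db$-closed, so it vanishes on $E$ by Lemma \ref{cut} with $D\to\infty$. Thus $f-\dbs\phi$ is a CR function near infinity. By Lemma \ref{est} (2), $\phi=O(\rho^{-n})$, and hence $\dbs\phi=O(\rho^{-3})$. Taking quotients of these functions, we obtain CR functions
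\begin{equation*}
\tilde{z}^{\alpha}=z^{\alpha}+O(1),\qquad\tilde{w}=w+O(\rho).
\end{equation*}

Consider the map $\zeta_{r}(\tilde{z},\tilde{w})+(1-\zeta_{r})(z,w)$ on $\{\rho>r/2\}$. After rescaling, its restriction to $\{r/2<\rho<4r\}$ converges smoothly to the standard embedding as $r\to\infty$. For large $r$ it is therefore an immersion that induces a strictly pseudoconvex CR structure. This structure is the given one for $\rho<r$ and the flat one for $\rho>2r$, so the Cayley transform closes it up by one point. Doing this on every end, with $r$ as large as we wish, proves (B).
\end{proof}

\section{Proofs of Theorem \protect\ref{PMT}, Corollary \protect\ref{Cor} and Theorem \protect\ref{Loc}}

\subsection{Proof for $\m\geq 0$}

We use the model sections $\psi_{I}^{0}:=\chi\psi_{I}$ and $\eta^{0}:=\eta(\chi z)$. Their horizontal derivatives are $O(\rho^{-1-\tau})$, hence square integrable. We also use the functions
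\begin{equation*}
F_{R}:=\Big(\frac{iR}{w+iR}\Big)^{n+1},\qquad R\geq 1.
\end{equation*}
They are CR for the flat structure, are $O(1)$ uniformly in $R$, and tend to $1$ locally smoothly as $R\to\infty$. For fixed $R$ they are $O(\rho^{-2n-2})$.

\begin{lemma}
\label{Pmass} Assume (B). If $\eta=\eta^{0}+\dbs\phi$ with $\phi$ smooth and compactly supported, then $\int_{N}\mathcal{P}(\eta)\,dV\leq\m(E)$.
\end{lemma}

\begin{proof}
Let $f_{R}:=\chi\cdot(F_{R}z^{1},z^{2},\dots,z^{n})$ and $\eta_{R}:=\eta(f_{R})+\dbs\phi$. If we multiply $f_{R}^{1}$ by $\zeta_{r}$, then Theorem \ref{Pan} applies by (\ref{exact}). Letting $r\to\infty$ and using the decay of $F_{R}$, we get $\int\mathcal{P}(\eta_{R})\,dV\leq 0$.

On $H_{n}$ we have $\mathring{Z}_{\ba}\mathring{Z}_{\bb}\mathring{Z}_{1}(F_{R}z^{1})=0$, because $\mathring{Z}_{\bb}\mathring{Z}_{1}(F_{R}z^{1})=i\delta_{1\beta}\partial_{t}(F_{R}z^{1})$ is again CR. Hence $\eta(f_{R})_{\bb\ba}=O(\rho^{-2-\tau})$ and $\mu=O(\rho^{-\tau})$, so $|e(f_{R})|\leq C\rho^{-2-2\tau}$, all uniformly in $R$. Also $\Fl(V(f_{R}))=0$. For large $r$, Lemma \ref{Jac} on $\{\rho\geq r\}$ therefore gives
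\begin{equation*}
\int_{N\setminus\{\rho>r\}}\mathcal{P}(\eta_{R})\,dV\leq\oint_{\rho=r}V(f_{R})\lrcorner\,dV+Cr^{2n-2\tau}.
\end{equation*}
Let $R\to\infty$, then let $r\to\infty$ and apply Lemma \ref{massV}.
\end{proof}

\begin{proposition}
\label{approx} For each $\epsilon>0$ there is a number $D$, depending only on $\epsilon$ and $(E,J,\theta)$, such that the following holds whenever $N_{D}$ is complete and $W\geq 0$ on $N_{D}$.

(1) If $N$ carries a bundle $K^{1-p}$ with $p=q/n$ and $1\leq q\leq n-1$, then there are forms $\hat{\psi}_{I}\in\psi_{I}^{0}+C_{c}^{\infty}(\Omega_{D})$ such that the mean of $\frac{1}{n}\|\nabla\hat{\psi}_{I}\|^{2}$ over $I$ is at most $p(1-p)\m(E)+\epsilon$.

(2) If (B) holds, then there is $\eta\in\eta^{0}+C_{c}^{\infty}(\Omega_{D})$ with $\|\nabla\eta\|^{2}\leq\m(E)+\epsilon$.
\end{proposition}

\begin{proof}
(1) Integrate (\ref{wf}) with $a=1-p$ and take the mean over $I$. The boundary term is $p(1-p)\m(E)$. So it suffices to make $\|\db\hat{\psi}_{I}\|^{2}+\|\dbs\hat{\psi}_{I}\|^{2}$ smaller than $\epsilon$.

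Fix $I$ and write $\psi=\psi_{I}^{0}$. Choose $j\in I$ and $k\notin I$. With no summation, the forms
\begin{equation*}
\psi-\db(\bar{z}^{j}\iota_{j}\psi)\qquad\text{and}\qquad\psi+\dbs(z^{k}\varepsilon_{k}\psi)
\end{equation*}
are $O(\rho^{-\tau})$. Let $\phi_{+}$ and $\phi_{-}$ be their products with $\zeta_{r}$. These have compact support in $E$, and
\begin{equation*}
\|\db\phi_{+}-\db\psi\|+\|\dbs\phi_{-}-\dbs\psi\|\leq Cr^{n-\tau}.
\end{equation*}

Let $\sigma=(\sigma_{+},\sigma_{-})$ be the component of $(\db\psi,\dbs\psi)$ in $L^{2}(\Omega_{D})$ that is orthogonal to all pairs $(\db\phi,\dbs\phi)$, where $\phi$ is a $(0,q)$-form in $C_{c}^{\infty}(\Omega_{D})$. The infimum we must estimate is $\|\sigma\|^{2}$. By orthogonality, $h:=\dbs\sigma_{+}=-\db\sigma_{-}$. So $\db h=0$ and $\dbs h=0$, and $h$ is smooth by hypoellipticity. Using Lemma \ref{cut},
\begin{equation}
\begin{split}
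\|\sigma\|^{2}&=(\sigma_{+},\db\psi)+(\sigma_{-},\dbs\psi)\leq Cr^{n-\tau}\|\sigma\|+|(h,\phi_{+}-\phi_{-})|\\
&\leq\big(Cr^{n-\tau}+4\|\phi_{+}-\phi_{-}\|/D\big)\|\sigma\|.
\end{split}
\label{res}
\end{equation}
Choose first $r$ and then $D$ large.

(2) For $\eta=\eta^{0}+\dbs\phi$ with $\phi\in C_{c}^{\infty}(\Omega_{D})$, Lemma \ref{Pmass} gives
\begin{equation*}
\|\nabla\eta\|^{2}\leq\m(E)+(n+2)\|\db\eta\|^{2}.
\end{equation*}
The infimum of $\|\db\eta\|$ is $\|\sigma\|$, where $\sigma$ is the component of $\db\eta^{0}$ orthogonal to all $\db\dbs\phi$. We have $\db\dbs\sigma=0$, and $\db\sigma=0$ since $\sigma$ is a limit of exact forms. So $\sigma$ is smooth, and Lemma \ref{cut} applies to $h:=\dbs\sigma$.

Since $|\db(F_{R}\eta^{0})|\leq C\rho^{-1-\tau}$ uniformly in $R$, we have $\db(F_{R}\eta^{0})\to\db\eta^{0}$ in $L^{2}$. Given $\delta>0$, we can thus choose $R$ and then $r$ such that $\phi_{+}:=\zeta_{r}F_{R}\eta^{0}$ satisfies $\|\db\phi_{+}-\db\eta^{0}\|\leq\delta$. As in (\ref{res}), $\|\sigma\|\leq\delta+4\|\phi_{+}\|/D$.
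\end{proof}

\begin{proof}[Proof of Theorem \ref{Loc}]
If $\m(E)<0$, both upper bounds in Proposition \ref{approx} are negative for small $\epsilon$. This settles the case (B). In the case (A) we pass to $\tilde{N}$ and use Lemma \ref{root}. Since $E$ is simply connected, it lifts to an isomorphic end $\tilde{E}$. The closed $D$-neighborhood of $\tilde{E}$ projects into $N_{D}$, and it is complete if $N_{D}$ is.
\end{proof}

In particular $\m(E)\geq 0$ under the hypotheses of Theorem \ref{PMT}, which we assume from now on.

\subsection{Proof for $\m\geq\ca$}

Take a minimizing sequence $f_{j}$ for (\ref{cap}) with $0\leq f_{j}\leq 1$. By the parallelogram law, $\nabla_{b}f_{j}$ and $\sqrt{W}f_{j}$ converge in $L^{2}$. A subsequence of $f_{j}$ converges weakly to a function $v$ with $0\leq v\leq 1$ and $L_{b}v=0$. By (\ref{hardy}), $(1-v)/\rho\in L^{2}(E)$. Lemma \ref{est} (2) with $s=n$ gives $v\to 1$, and then (3) gives $v=1+O(\rho^{-\tau})$. By the strong maximum principle $v>0$. Integration by parts gives
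\begin{equation*}
b_{n}\Fl(\nabla_{b}v)=\int_{N}\big(b_{n}\langle\nabla_{b}v,\nabla_{b}f_{j}\rangle+Wvf_{j}\big)dV\longrightarrow\ca(E).
\end{equation*}

For $0\leq s\leq 1$ put $u_{s}:=(1-s)v+s$ and $\theta_{s}:=u_{s}^{2/n}\theta$. Since $L_{b}u_{s}=sW$, the scalar curvature of $\theta_{s}$ is nonnegative. By Lemma \ref{mass} (2), its mass is
\begin{equation}
\m_{s}=\m(E)-(1-s)\,\ca(E).  \label{ms}
\end{equation}
For $s>0$ the form $\theta_{s}$ is complete, so $\m_{s}\geq 0$. Letting $s\to 0$ proves (\ref{main}).

\subsection{The case $\m=\ca$}

Suppose that $\m(E)=\ca(E)$. Then $\m_{s}\to 0$ as $s\to 0$, by (\ref{ms}).

\begin{lemma}
\label{par} Condition (A) holds. For $\theta_{0}$, the bundle $\Lambda^{0,q}\otimes K^{1-q/n}$ over $\tilde{N}$ has an orthonormal frame that is parallel in the horizontal directions.
\end{lemma}

\begin{proof}
Identify the unitary frames of $\theta$ and $\theta_{s}$ by $Z_{\alpha}\mapsto u_{s}^{-1/n}Z_{\alpha}$. The connections on $K$ then differ by a global $1$-form. Adding $a$ times this form to the connection of a bundle $K^{a}$ for $\theta$ gives a bundle $K^{a}$ for $\theta_{s}$. All these data converge locally smoothly as $s\to 0$, and (\ref{af}) and (\ref{hardy}) hold uniformly in $s$.

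Apply Proposition \ref{approx} to $\theta_{s}$ with $\epsilon=s$, using part (2) on $N$ under (B), and part (1) on $\tilde{N}$ under (A). Let $\psi^{(s)}$ be one of the resulting sections and $\psi^{0}$ its model. Then $\|\nabla\psi^{(s)}\|\to 0$. By (\ref{hardy}), $\min\{1,|\psi^{(s)}-\psi^{0}|\}/\rho$ is bounded in $L^{2}(E)$. So on a fixed large annulus, $|\psi^{(s)}|\leq 3$ on at least half of the volume. By the local Poincar\'{e} inequality \cite{Je} and connectedness, $\psi^{(s)}$ is bounded in $L_{loc}^{2}$.

A weak limit $\psi$ is horizontally parallel for $\theta_{0}$, hence smooth, and $(\psi-\psi^{0})/\rho\in L^{2}(E)$ by (\ref{hardy}). Since $1/\rho\notin L^{2}(E)$, all the limit sections approach their models along some sequence of points tending to infinity. Their inner products are constant, so they are orthonormal. Under (B) this shows that $K$ is trivial, so (A) holds. Under (A) it gives the required frame.
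\end{proof}

\begin{lemma}
The torsion and the curvature of $\theta_{0}$ vanish.
\end{lemma}

\begin{proof}
In the frame of Lemma \ref{par}, the connection form is $S\theta_{0}$ for a matrix function $S$. By (\ref{conn}), the curvature of the bundle is
\begin{equation}
\Omega_{\gamma}{}^{\kappa}\varepsilon_{\kappa}\iota_{\gamma}-(1-p)\Omega_{\gamma}{}^{\gamma}=S\,d\theta_{0}+dS\wedge\theta_{0}.  \label{flat}
\end{equation}
The right side has no $(2,0)$-part. By (\ref{curv}), the $(2,0)$-part of $\Omega_{\gamma}{}^{\kappa}$ is the trace-free matrix $-iA_{\gamma\beta}\theta^{\beta}\wedge\theta^{\kappa}$. Since $\mathfrak{sl}(n,\mathbb{C})$ acts faithfully on $\Lambda^{0,q}$ and $n\geq 2$, we get $A_{\gamma\beta}=0$.

Now (\ref{curv}) gives $T\lrcorner\,\Omega_{\gamma}{}^{\kappa}=0$. So $dS$ vanishes on $\xi$, and $S$ is constant. The curvature decays on $E$, so $S=0$. Then (\ref{flat}) gives $R_{\gamma\bar{\kappa}\alpha\bb}=\delta_{\gamma\kappa}c_{\alpha\bb}$ for some $c_{\alpha\bb}$. Taking $\gamma=\kappa\neq\alpha$ and using the symmetry in $\gamma,\alpha$, we find $c_{\alpha\bb}=0$.
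\end{proof}

Thus $\theta_{0}$ is locally isomorphic to $\mathring{\theta}$ \cite{We}, and there is a developing map $\Phi:(\tilde{N},\theta_{0})\to(H_{n},\mathring{\theta})$.

\begin{lemma}
The map $\Phi$ is injective, $N=\tilde{N}$, and $\Phi(E)$ is a neighborhood of infinity.
\end{lemma}

\begin{proof}
For the Webster metrics, $\Phi$ is a local isometry, and a lift $\tilde{E}$ of $E$ is a complete manifold with compact boundary. Let $B$ be a Heisenberg ball containing $\Phi(\partial\tilde{E})$. By path lifting, $\Phi:\tilde{E}\setminus\Phi^{-1}(B)\to H_{n}\setminus B$ is a covering. It is nonempty, because $\tilde{E}$ has points arbitrarily far from its boundary. As $H_{n}\setminus B$ is simply connected, each sheet is a copy of it. A sheet is closed and noncompact with compact boundary, so it contains all points of $\tilde{E}$ near infinity. Hence there is exactly one sheet, and $\Phi$ is proper on $\tilde{E}$.

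Apply (\ref{main}) to $(\tilde{N},\theta_{s})$: the capacity of $\tilde{E}$ is at most $\m_{s}$. The Dirichlet integral for $\theta_{s}$ is $\int u_{s}^{2}|\nabla_{b}f|^{2}dV$, and $u_{0}\leq u_{s}$. So there are functions $0\leq f_{j}\leq 1$ on $\tilde{N}$, admissible in (\ref{cap}) for $\tilde{E}$, whose Dirichlet integrals for $\theta_{0}$ tend to $0$. By the Poincar\'{e} inequality and (\ref{hardy}), we may assume that $f_{j}\to 1$ almost everywhere. Define
\begin{equation*}
g_{j}(y):=\Big(\sum_{\Phi(x)=y}f_{j}(x)^{2}\Big)^{1/2},\qquad y\in H_{n}.
\end{equation*}
Since $\Phi$ is proper on the support of $f_{j}$, the function $g_{j}$ is Lipschitz, and it equals $1$ near infinity. By the Cauchy-Schwarz inequality its Dirichlet integral is at most that of $f_{j}$. The Sobolev inequality \cite{FS} shows that $g_{j}\to 1$ almost everywhere along a subsequence.

If $\Phi$ were not injective, two disjoint open sets would have the same image, and $\liminf g_{j}\geq\sqrt{2}$ almost everywhere on it. So $\Phi$ is injective. The image of every lift of $E$ is a neighborhood of infinity, so there is only one lift, and $N=\tilde{N}$.
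\end{proof}

This gives the description in Theorem \ref{PMT}, with $\Lambda=H_{n}\setminus\Phi(N)$ and $u=1/v$.

Conversely, suppose that $N$ has this form, and put $\hat{v}:=1/u$. Then $L_{b}\hat{v}=0$, so $\hat{v}=1+O(\rho^{-\tau})$ by Lemma \ref{est} (3). As $\hat{v}^{2/n}\theta=\mathring{\theta}$ has mass zero, Lemma \ref{mass} gives $\m(E)=b_{n}\Fl(\nabla_{b}\hat{v})$. Integrating the identity
\begin{equation*}
b_{n}|\nabla_{b}f|^{2}+Wf^{2}=b_{n}\hat{v}^{2}|\nabla_{b}(f/\hat{v})|^{2}+b_{n}\dv(f^{2}\nabla_{b}\hat{v}/\hat{v})
\end{equation*}
shows that $\ca(E)\geq\m(E)$, so equality holds.

Finally, if $\m(E)=0$, then $\ca(E)=0$ and $v\equiv 1$. So $\theta=\mathring{\theta}$, and completeness forces $\Lambda=\emptyset$. Theorem \ref{PMT} is proved.

\begin{proof}[Proof of Corollary \ref{Cor}]
In case (1), $\tilde{N}$ has a CR developing map into $S^{2n+1}$. So $c_{1}(\xi_{1,0})$ vanishes on $\tilde{N}$, and (A) holds. In case (2), (B) holds by Proposition \ref{close}.
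\end{proof}

\section{Proof of Theorem \protect\ref{Pen}}

A change of $J$ and a change of $\theta$ in a thin layer both affect $W$ and the p-mean curvature, but in different proportions. We combine them so that the main effects on $W$ cancel.

\subsection{A deformation in a thin layer}

Give $S^{2n+1}\subset\mathbb{C}^{n+1}$, with coordinates $\zeta^{0},\dots,\zeta^{n}$, the standard CR structure $\hat{J}$ and the contact form $\hat{\theta}=\frac{i}{2}\sum(\zeta^{j}d\bar{\zeta}^{j}-\bar{\zeta}^{j}d\zeta^{j})$. Its scalar curvature is $n(n+1)$. Put
\begin{equation*}
x:=1-|\zeta^{0}|^{2},\qquad y:=x-\tfrac{1}{2},\qquad\Sigma:=\{y=0\},\qquad\nu:=\nabla_{b}x/|\nabla_{b}x|.
\end{equation*}
Since $|\nabla_{b}x|^{2}=2x(1-x)$, the hypersurface $\Sigma\cong S^{1}\times S^{2n-1}$ has no characteristic points.

For a function $f(x)$ with compact support in $(0,1)$, define $J_{f}$ by $J_{f}\nu=e^{-f}\hat{J}\nu$ and $J_{f}\hat{J}\nu=-e^{f}\nu$, with $J_{f}=\hat{J}$ on the orthogonal complement of $\nu,\hat{J}\nu$. This is the lift of the $U(n)$-invariant K\"{a}hler structure on $\mathbb{CP}^{n}$ with momentum profile $\Theta=2x(1-x)e^{f}$. So $J_{f}$ is integrable, and its Tanaka-Webster curvature is half the scalar curvature of the base. By the formula for Calabi's ansatz (see \cite{HS}), it equals
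\begin{equation}
W_{f}=\frac{n(n-1)}{x}-\frac{(x^{n-1}\Theta)^{\prime\prime}}{2x^{n-1}}.  \label{cal}
\end{equation}
For $(J_{f},\hat{\theta})$ we have $|\nabla_{b}x|^{2}=\Theta$, and the unit normal is $\nu_{f}=e^{f/2}\nu$. The coefficients of the sublaplacian involve only $f$ and $f^{\prime}$. We write $L_{f}$ for the operator $L_{b}$ of this structure.

\begin{lemma}
\label{layer} Let $u_{0}>0$ be smooth with $L_{0}u_{0}>0$ on $\{|y|\leq\frac{1}{4}\}$. Then there are $f$ and $u$, equal to $0$ and $u_{0}$ outside a compact subset of $\{|y|<\frac{1}{4}\}$ and arbitrarily $C^{0}$-close to them, such that $L_{f}u>0$ and $\Sigma$ has negative p-mean curvature for $(J_{f},u^{2/n}\hat{\theta})$ in the direction of increasing $x$.
\end{lemma}

\begin{proof}
Fix $h\in C_{c}^{\infty}(-1,1)$ with $h(0)=0$ and $h^{\prime}(0)=1$. Fix $0\leq\beta\in C_{c}^{\infty}(-\frac{1}{4},\frac{1}{4})$ with $\beta=1$ near $0$. Put
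\begin{equation*}
f:=-k\delta\,h(y/\delta),\qquad g:=-l\delta\,\beta(y)\sqrt{\delta^{2}+y^{2}},\qquad u:=u_{0}\exp\Big(g-\frac{f}{2b_{n}}\Big).
\end{equation*}
We choose $k$ large, then $l$ large, then $\delta$ small.

The p-mean curvature of $\Sigma$ is $u^{-2-2/n}\dv(u^{2+1/n}\nu_{f})$, with the divergence taken for $\hat{\theta}$. Now
\begin{equation*}
u^{2+1/n}\nu_{f}=(u_{0}e^{g})^{2+1/n}\,e^{f/(4n+4)}\,\nu.
\end{equation*}
On $\Sigma$ we have $f^{\prime}=-k$ and $g^{\prime}=0$. So the p-mean curvature is negative once $k$ is large, independently of $l$ and $\delta$.

On $\{|y|\leq\delta\}$, the sublaplacian contributes $\frac{1}{2}\Theta f^{\prime\prime}$ to $L_{f}u/u$, and (\ref{cal}) contributes $-\frac{1}{2}\Theta f^{\prime\prime}$. These cancel. If $l\delta\leq 1$, we are left with
\begin{equation*}
L_{f}u/u\geq-b_{n}\Theta g^{\prime\prime}-C_{k}\geq\tfrac{1}{3}b_{n}\Theta l-C_{k},
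\end{equation*}
which is positive for large $l$. On $\{|y|\geq\delta\}$ we have $f=0$, $|g|+|g^{\prime}|\leq Cl\delta$ and $g^{\prime\prime}\leq Cl\delta$. So there $L_{f}u/u\geq L_{0}u_{0}/u_{0}-Cl\delta>0$ for small $\delta$.
\end{proof}

\subsection{The two constructions}

Let $G:=|1-\zeta^{n}|^{-n}$ and $G^{\prime}:=|1-\zeta^{0}|^{-n}$. They are multiples of the Green's functions of $L_{0}$, with poles $P\in\{x=1\}$ and $P^{\prime}\in\{x=0\}$. The Cayley transform identifies $(S^{2n+1}\setminus\{P\},G^{2/n}\hat{\theta})$ with $H_{n}$. Put
\begin{equation*}
u_{0}:=G+s-\lambda G^{\prime},\qquad s>0,\ \lambda\geq 0.
\end{equation*}
Away from the poles, $L_{0}u_{0}=n(n+1)s>0$. Near infinity, $u_{0}/G=1+c(s-\lambda)\rho^{-2n}+O(\rho^{-2n-1})$ with $c>0$. So the end at $P$ is asymptotically flat of order $2n$, and by Lemma \ref{mass} (2) its mass is a fixed positive multiple of $s-\lambda$. Lemma \ref{layer} does not change this end.

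For (1), take $\lambda=0$ and $\Omega=\{x\leq\frac{1}{2}\}$, and apply Lemma \ref{layer}. For small $s$ and $\delta$, the Levi metric and the volume form are within a factor $2$ of those of $H_{n}$. On $H_{n}$, the horizontal field $(1+|z|^{2})^{-1/2}\re(z^{\alpha}\mathring{Z}_{\alpha})$ is bounded and has positive divergence. By the divergence theorem, the p-area of any hypersurface enclosing $\Omega$ is therefore at least a positive constant independent of $s$. Multiply the contact form by a fixed number to make this constant $1$, and take $s$ small.

For (2), choose $\lambda>0$ so small that $G>\lambda G^{\prime}$ on $\{x\geq\frac{1}{4}\}$, and take $s<\lambda$. Apply Lemma \ref{layer} and restrict to $\{y\geq 0\}\setminus\{P\}$. Then $W>0$ and $\m<0$. The p-mean curvature of the boundary has the sign of
\begin{equation*}
\mathcal{B}u:=\nu_{f}u+\kappa u<0,\qquad\kappa:=\tfrac{n}{2n+1}\dv\nu_{f}.
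\end{equation*}
For small $\delta^{\prime}>0$ put $\varphi:=-\mathcal{B}u/(\nu_{f}x-\delta^{\prime}\kappa)>0$ on $\Sigma$, and extend $\varphi$ as a constant along the flow lines of $\nu$. The function $\tilde{u}:=u-\delta^{\prime}\beta\varphi e^{-y/\delta^{\prime}}$ satisfies $\mathcal{B}\tilde{u}=0$ on $\Sigma$. On $\{0\leq y\leq\frac{1}{4}\}$,
\begin{equation*}
L_{f}\tilde{u}\geq L_{f}u+(b_{n}\Theta\beta\varphi/\delta^{\prime}-C)e^{-y/\delta^{\prime}}
\end{equation*}
with $C$ independent of $\delta^{\prime}$. As $\delta^{\prime}\to 0$, the last term becomes positive where $\beta=1$, and its negative part tends uniformly to $0$ elsewhere. So $(J_{f},\tilde{u}^{2/n}\hat{\theta})$ has the required properties for small $\delta^{\prime}$. \qed

\section{Examples}
\label{SEx}

\textbf{Example 1.} (Equality) Let $\varphi$ be a smooth, concave, increasing function on $[0,\infty)$ with $\varphi(s)=s$ near $0$ and $\varphi(s)\geq c\sqrt{s}$ for large $s$, where $c>0$. Put $u:=1+\varphi(\rho^{-2n})$. Then $u^{2/n}\mathring{\theta}$ is complete on $H_{n}\setminus\{0\}$, has $W\geq 0$, and satisfies $\m=\ca>0$ at infinity. The second end is asymptotically flat if $\varphi(s)=s$. It is asymptotic to a cylinder over $S^{2n}$ if $\varphi(s)$ is asymptotic to $\sqrt{s}$. In particular, the constant in (\ref{main}) is sharp.

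\medskip

\textbf{Example 2.} ((B) without (A)) Let $V$ be the blow-up of $\mathbb{CP}^{n}$ at a point, with hyperplane class $h$ and exceptional class $e$. A profile $\Theta$ on $[1,n]$ that is positive inside and vanishes at the endpoints with slopes $2$ and $-2$ defines a K\"{a}hler metric in the class $2\pi(nh-e)$. Choose it so that $x^{n-1}\Theta$ is concave and $\Theta=2x(1-x/n)$ near $x=n$. The associated circle bundle $M$ has $W>0$ by (\ref{cal}), and it is spherical near $\{x=n\}$.

The group $\pi_{2}(M)$ is the kernel of $nh-e$ on $H_{2}(V;\mathbb{Z})$. On a generator, $c_{1}=(n+1)h-(n-1)e$ takes the value $n+1-n(n-1)$, which is prime to $n$. So (A) fails.

Remove from the spherical part of $M$ a countable compact set $\{P_{j}\}$, and multiply the contact form by $(\sum_{j}2^{-j}G_{P_{j}})^{2/n}$, where the $G_{P_{j}}$ are the Green's functions of $L_{b}$. The result is complete, has $W=0$, and satisfies (B). It may have infinitely many ends, and Theorem \ref{PMT} applies at each isolated $P_{j}$.

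\section{Appendix: Notation and basic formulas}

We follow \cite{We} and \cite{Lee}. Let $\xi=\ker\theta$, let $T$ be the Reeb field, and let $\{Z_{\alpha}\}$ be a unitary frame of $\xi_{1,0}$. The coframe dual to $\{T,Z_{\alpha},Z_{\ba}\}$ is $\{\theta,\theta^{\alpha},\theta^{\ba}\}$. Repeated indices are summed, whether barred or not. The skew-Hermitian connection forms $\theta_{\alpha}{}^{\beta}$ and the symmetric torsion $A_{\alpha\beta}$ are determined by
\begin{equation}
d\theta=i\theta^{\alpha}\wedge\theta^{\ba},\qquad d\theta^{\beta}=\theta^{\alpha}\wedge\theta_{\alpha}{}^{\beta}+A_{\bb\ba}\,\theta\wedge\theta^{\ba}.  \label{SE}
\end{equation}
The curvature forms $\Omega_{\gamma}{}^{\kappa}=d\theta_{\gamma}{}^{\kappa}-\theta_{\gamma}{}^{\alpha}\wedge\theta_{\alpha}{}^{\kappa}$ are
\begin{equation}
\begin{split}
\Omega_{\gamma}{}^{\kappa}={}&R_{\gamma\bar{\kappa}\alpha\bb}\theta^{\alpha}\wedge\theta^{\bb}-iA_{\gamma\beta}\theta^{\beta}\wedge\theta^{\kappa}+iA_{\bar{\kappa}\bb}\theta^{\bar{\gamma}}\wedge\theta^{\bb}\\
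&+(A_{\gamma\beta,\bar{\kappa}}\theta^{\beta}-A_{\bar{\kappa}\bb,\gamma}\theta^{\bb})\wedge\theta.
\end{split}
\label{curv}
\end{equation}
Here $R_{\gamma\bar{\kappa}\alpha\bb}$ has the symmetries of a K\"{a}hler curvature tensor, $R_{\alpha\bb}=R_{\gamma\bar{\gamma}\alpha\bb}$ and $W=R_{\alpha\ba}$.

Subscripts denote covariant derivatives, taken from left to right, and $0$ stands for $T$. For a function $f$,
\begin{equation}
f_{\alpha\beta}=f_{\beta\alpha},\qquad f_{\alpha\bb}-f_{\bb\alpha}=i\delta_{\alpha\beta}f_{0},\qquad f_{0\alpha}-f_{\alpha 0}=A_{\alpha\beta}f_{\bb}.  \label{commf}
\end{equation}
For a section $\psi$ of a bundle with curvature $F$,
\begin{equation}
\psi_{\alpha\bb}-\psi_{\bb\alpha}=i\delta_{\alpha\beta}\psi_{0}-F(Z_{\alpha},Z_{\bb})\psi.  \label{comm}
\end{equation}
We put $|\nabla^{\prime}\psi|^{2}=\sum|\psi_{\alpha}|^{2}$, $|\nabla^{\prime\prime}\psi|^{2}=\sum|\psi_{\ba}|^{2}$ and $|\nabla\psi|^{2}=|\nabla^{\prime}\psi|^{2}+|\nabla^{\prime\prime}\psi|^{2}$. The $L^{2}$ norm is written $\|\cdot\|$.

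The Levi metric is $d\theta(\cdot,J\cdot)$, and adding $\theta^{2}$ gives the Webster metric. The volume form is $dV=\theta\wedge(d\theta)^{n}$, and $\dv(X^{\alpha}Z_{\alpha})=X^{\alpha}{}_{,\alpha}$. We put $\nabla_{b}u=u_{\ba}Z_{\alpha}+u_{\alpha}Z_{\ba}$ and $\Delta_{b}=-\dv\nabla_{b}$. The scalar curvature of $u^{2/n}\theta$ is $u^{-1-2/n}L_{b}u$.

A point of a hypersurface is characteristic if the tangent space there equals $\xi$. At the other points there is a horizontal unit normal $\nu$. The p-area element is $\nu\lrcorner\,dV$ and the p-mean curvature is $\dv\nu$. The hypersurface is p-minimal if $\dv\nu=0$.

On $H_{n}=\mathbb{C}^{n}\times\mathbb{R}$ we use
\begin{equation*}
\mathring{\theta}=dt+\tfrac{i}{2}(z^{\alpha}d\bar{z}^{\alpha}-\bar{z}^{\alpha}dz^{\alpha}),\qquad\mathring{Z}_{\alpha}=\partial_{z^{\alpha}}+\tfrac{i}{2}\bar{z}^{\alpha}\partial_{t},\qquad w=t+\tfrac{i}{2}|z|^{2}.
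\end{equation*}
Our $z$ is $\sqrt{2}$ times the coordinate of \cite{CC}, and $\rho=|w|^{1/2}$ is the same norm as there.

\end{document}
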